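\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}\renewcommand{\AA}{\mathbb A}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}\newcommand{\ft}{\mathfrak t}\newcommand{\fn}{\mathfrak n}
\newcommand{\bs}{\mathbf s}\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\al}{\alpha}\newcommand{\la}{\lambda}\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Spec}{Spec}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
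\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title[Quantum period of the moduli space of principal bundles]{The quantum period of the moduli space of principal bundles over a Riemann surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the quantum period of the moduli space of semistable $G$-bundles over a Riemann surface of genus $g\geq2$, for every simple group $G$. The answer is a sum of Verlinde type over the spectrum of the Langlands dual periodic Toda lattice. The genus enters as the exponent of the Jacobian of the Toda eigenvalues with respect to the Floquet exponents.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Sigma$ is a compact Riemann surface of genus $g\geq2$ and $G$ is a complex simple group of adjoint type and rank $r$. Choose a maximal torus $T$, with Lie algebra $\ft$, Weyl group $W$, coweight lattice $\Lambda$ and coroot lattice $\Lambda_0$. Write $\theta$ for the highest root, $2\rho$ for the sum of the positive roots and $h^\vee$ for the dual Coxeter number, and put
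$$
(a,b)=\frac1{2h^\vee}\sum_\al\al(a)\al(b),\qquad \delta(a)=\prod_{\al>0}\al(a),\qquad a,b\in\ft .
$$
Given $\nu\in\Lambda$, let $M$ be the moduli space of semistable $G$-bundles on $\Sigma$ with the topological type of a $T$-bundle of degree $\nu$. It is a projective variety of dimension $(g-1)\dim G$. The stable bundles without automorphisms form a smooth open subset $M^\circ$, and a multiple $-mK$ of its anticanonical bundle extends to a very ample bundle on $M$. We exclude one case, the trivial type for $G=PGL_2$ and $g=2$, where the non-stable bundles form a divisor.

The quantum period of a Fano manifold is the series
\begin{equation}\label{eq:GW}
1+\sum_{N\geq2}\langle\psi^{N-2}\,\mathrm{pt}\rangle_N\,t^N
\end{equation}
of genus zero Gromov--Witten invariants, where $N$ is the anticanonical degree. It solves the quantum differential equation, and it is the invariant by which a Fano manifold is matched with its mirror~\cite{CCGK}. The moduli spaces of vector bundles with fixed determinant and coprime rank and degree are Fano manifolds, and they are finite covers of $M$ for $G=PGL_{r+1}$. In general $M$ and its covers are singular. But \eqref{eq:GW} concerns only the curves through a general point, and it can be written in a way which does not need smoothness.

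Let $x$ be the coordinate of $\PP^1$ and $u=1/x$. Fix a very general $\cE\in M^\circ$, and let $H_N$ be the space of maps $f:\PP^1\to M^\circ$ of anticanonical degree $N$ with $f(\infty)=\cE$. It has pure dimension $N$. Let $\bs$ be the vector formed by a basis of sections of $-mK$. Then $f^*\bs$ is a vector of polynomials in $u$ of degree at most $mN$, with constant term $\bs(\cE)$. The remaining coefficients embed $H_N$ in a vector space $V_N$, which we grade by giving the coefficients of $u^j$ weight $j$. Let $Q_N$ be the closure of $H_N$, and define $p_N$ and the \emph{quantum period} $\cP$ by
\begin{equation}\label{eq:def}
p_N=\lim_{\tau\to1}\,(1-\tau)^N\sum_i\dim\CC[Q_N]_i\,\tau^i,\qquad \cP(t)=\sum_{N\geq0}p_Nt^N .
\end{equation}
In the coprime case this is the series \eqref{eq:GW} (proposition~\ref{prop:smooth}). Given a suitable anticanonical divisor, $N!\,p_N$ is an actual number of rational curves (remark~\ref{rem:count}).

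We compute $\cP$ in terms of the periodic Toda lattice. Let $\al_1,\dots,\al_r$ be the simple roots, write $\theta^\vee=\sum a_i\al_i^\vee$ and put $\al_0^\vee=-\theta^\vee$. On the dual torus, with characters $e^\la$ for $\la\in\Lambda$, consider
\begin{equation}\label{eq:toda}
D_1=(\partial,\partial)-\sum_{i=0}^r(\al_i^\vee,\al_i^\vee)\,q_i\,e^{\al_i^\vee},\qquad q=q_0q_1^{a_1}\cdots q_r^{a_r},
\end{equation}
where $I(\partial)e^b=I(b)e^b$ for a polynomial $I$ on $\ft$. It belongs to a commuting family $D_1,\dots,D_r$. The eigenvalues $E_j(b)$ of $D_j$ on the Floquet solution $e^b(1+\cdots)$ are power series in $q$, whose coefficients are rational in $b$ and are found by an elementary recursion. Let $J(b)$ be the Jacobian $\det(\partial E_j/\partial b_i)$, scaled so that $J=\delta+O(q)$. For $\nu=0$ our result is
$$
\cP(t)=\sum_{\la\in\Lambda}\left(\frac{(-1)^{2\rho(\la)}\,\delta(a)}{J(a+\la)}\right)^{g-1}\Bigg|_{a=0},\qquad q=t^{2h^\vee},
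$$
where each $W$-orbit is summed before setting $a=0$. Theorem~\ref{thm:main} gives the formula for every $\nu$.

The earlier computations known to us are in rank two and odd degree. There the quantum cohomology ring was found by Donaldson~\cite{Do} for $g=2$, predicted for all $g$ in~\cite{BJSV}, and determined by Mu\~noz~\cite{Mu}. The quantum period was obtained by Belmans, Galkin and Mukhopadhyay~\cite{BGM} from toric degenerations. Here we determine the quantum period, though not the whole ring, for all groups at once. From~\cite{Mu} we take the idea of treating a rational curve in $M$ as a bundle on $\Sigma\times\PP^1$. We then read this bundle along the other ruling, as a map from $\Sigma$ to a space of bundles on $\PP^1$. This gives a compactification for any $G$, and leads to Nekrasov's partition function~\cite{Ne}, whose relation with \eqref{eq:toda} is due to Braverman and Etingof~\cite{Br,BE}. The use of graph spaces and of their regularity properties goes back to Givental~\cite{Gi}. In physics, sums over vacua of a $(g-1)$-th power appear in~\cite{NS}, and the classical limit of $J$ appears in the measure of the Coulomb branch integral~\cite{MM}.

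Section~\ref{sec:free} deals with the spaces $H_N$ and the meaning of $p_N$. In section~\ref{sec:thick} we collect what we need about the thick affine Grassmannian and instanton counting. In section~\ref{sec:sections} we express $p_N$ as an integral over a space of stable sections, and in section~\ref{sec:comp} we evaluate this integral. Section~\ref{sec:toda} identifies the subleading term of Nekrasov's function with the Toda Jacobian (proposition~\ref{prop:jac}) and completes the proof. Section~\ref{sec:ex} treats large genus and $G=PGL_2$.

\section{Rational curves through a general point}\label{sec:free}

The stack $\Bun$ of all $G$-bundles on $\Sigma$ of the given type is smooth and irreducible. Its line bundle $\cL=\det R\Gamma(\Sigma,\ad)^{-1}$ restricts to $-K$ on $M^\circ$. The sections $\bs$ of $\cL^m$ extend to $\Bun$, by the next lemma, and vanish at the unstable bundles. See~\cite{Ra,Fa} for the construction of $M$ and these properties of $\cL$.

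\begin{lem}\label{lem:codim}
The complement of $M^\circ$ in $\Bun$ has codimension at least two. Every reduction of the very general bundle $\cE$ to a parabolic subgroup with nilradical $\fn$ satisfies $-\deg\fn\geq(g-1)\dim\fn$.
\end{lem}

\begin{proof}
The parabolic reductions with given $\deg\fn$ form a stack of dimension $\dim\Bun-(g-1)\dim\fn-\deg\fn$. This proves the second claim. A non-stable bundle has a reduction to a maximal parabolic with $\deg\fn\geq0$, and then $(g-1)\dim\fn+\deg\fn\geq2$ outside the excluded case. A stable bundle with an automorphism reduces to the centraliser $G'$ of a nontrivial element of finite order. Such bundles have codimension at least $(g-1)(\dim G-\dim G')\geq2$.
\end{proof}

The \emph{degree} of a $G$-bundle $\cF$ on $\Sigma\times\PP^1$ is $c_2(\ad\cF)$. By Riemann--Roch it is the degree of $\cL$ on the associated map $\PP^1\to\Bun$. A \emph{framing} of $\cF$ is an isomorphism with $\cE$ over $\Sigma\times\infty$.

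\begin{lem}\label{lem:free}
The framed bundles of degree $N$ form a smooth space of pure dimension $N$, in which $H_N$ is open and dense.
\end{lem}

\begin{proof}
Restriction to $\Sigma\times\infty$ maps the stack of bundles on $\Sigma\times\PP^1$ to the stack of bundles on $\Sigma$. Apply generic smoothness to a countable stratification of the source. As $\cE$ is very general, $H^1(\ad\cF)\to H^1(\Sigma,\ad\cE)$ is onto for every framed $\cF$.

Let $\pi$ be the projection to $\PP^1$. Then $\pi_*\ad\cF=0$, and the sheaf $\mathcal T=R^1\pi_*\ad\cF$ is generated by global sections at $\infty$. So $\mathcal T$ is a sum of a torsion sheaf and line bundles of non-negative degree. For every $x$,
$$
H^2\big(\ad\cF(-\Sigma\times x)\big)=H^1(\PP^1,\mathcal T(-x))=0 .
$$
Taking $x=\infty$, framed bundles are unobstructed, and Riemann--Roch gives the dimension $N$. The vanishing also shows that restriction to $\Sigma\times x$ is a smooth map near $\cF$, for every $x$. By lemma~\ref{lem:codim}, among the unframed bundles near $\cF$, those with some fibre outside $M^\circ$ have positive codimension. The same then holds in the fibre over a very general $\cE$.
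\end{proof}

Let $\tau\in\CC^*$ act by the substitution $u\mapsto\tau u$, and let $z$ be the equivariant parameter. Integrals over spaces with proper fixed locus are defined by localisation.

\begin{lem}\label{lem:push}
Let $\cK$ be a Deligne--Mumford stack with a $\CC^*$-action, containing $H_N$ as an invariant open subset. Let $[\cK]$ be an equivariant cycle class which restricts to $[H_N]$. Suppose that $H_N\subset V_N$ extends to a proper equivariant map $\phi:\cK\to V_N$ with $\dim\phi(\cK-H_N)<N$. Then $\int_{[\cK]}1=p_Nz^{-N}$.
\end{lem}

\begin{proof}
The class $\phi_*[\cK]-[Q_N]$ has dimension $N$ and comes from a subvariety of smaller dimension, so it vanishes. The integral of $1$ over $Q_N$ is $z^{-N}$ times the leading coefficient of the Hilbert series.
\end{proof}

\begin{prop}\label{prop:smooth}
Let $X$ be the moduli space of stable vector bundles of rank $r+1$ with fixed determinant of coprime degree. Then its quantum period \eqref{eq:GW} is the series $\cP$ of $G=PGL_{r+1}$ and the corresponding type.
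\end{prop}

\begin{proof}
The map $X\to\Bun$ is \'etale, and finite over its image. Choose a point of $X$ over $\cE$. Based maps to the image lift uniquely to based maps to $X$.

Let $\cK$ be the space of stable maps to $X\times\PP^1$ of degree $(N,1)$ which have a single point over $\infty$ and send it to the chosen point. Localisation gives $\int_{[\cK]^{\rm vir}}1=z^{-N}\langle\psi^{N-2}\mathrm{pt}\rangle_N$. Givental's contraction~\cite{Gi}, which replaces bubbles by base points, is a proper map $\cK\to V_N$. By lemma~\ref{lem:free}, the maps without bubbles form a smooth space of dimension $N$ with $H_N$ dense. A map with bubbles has a main component of degree $N'<N$. It has at most $(N-N')/2$ base points, because $-K_X$ is divisible by two. These contribute a set of dimension at most $N'+(N-N')/2<N$, and lemma~\ref{lem:push} applies.
\end{proof}

\begin{rem}\label{rem:count}
Suppose that $s$ is a section of $-K$ with $s(\cE)=1$, and that no non-constant map $\AA^1\to M-\{s=0\}$ passes through $\cE$. Then $f\mapsto f^*s$ extends to a map $Q_N\to\AA^N$, since the $m$-th root of $f^*s^m$ depends polynomially on its coefficients. The fibre over zero is the origin, so this map is finite. The weights of $\AA^N$ are $1,\dots,N$, so its degree is $N!\,p_N$. Thus $N!\,p_N$ counts the $f\in H_N$ which meet $\{s=0\}$ at $N$ prescribed general points of $\PP^1$. Compare~\cite{Ma}.
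\end{rem}

\section{The thick affine Grassmannian}\label{sec:thick}

We recall some standard facts~\cite{Ka,BFG}. Let $\cG$ be the scheme of $G$-bundles on $\PP^1$ trivialised on the formal neighbourhood of $\infty$. It is acted on by $G((u))$ and $\CC^*$. A point is determined by the space $\cW\subset\fg((u))$ of sections of the adjoint bundle over $\PP^1-\infty$. This embeds $\cG$ as a closed subscheme of the Sato Grassmannian of $\fg((u))$. For $\la\in\Lambda$ let $y_\la$ be the point with
$$
\cW=\ft[u^{-1}]\oplus\bigoplus_\al u^{\al(\la)}\fg_\al[u^{-1}].
$$

Let $\cG_B$ be the open set where the adjoint bundle splits with degrees in $[-B,B]$. Let $Y$ be its quotient by the kernel of $G[[u]]\to G(\CC[u]/u^n)$. For $n\gg B$ this is a smooth quasi-projective variety, on which the equivariant line bundle $L=\det R\Gamma(\PP^1,\ad(-\infty))^{-1}$ is ample. In equivariant $K$-theory,
\begin{equation}\label{eq:TY}
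T_Y=\sum_{j=1}^{n-1}u^j\fg-R\Gamma(\PP^1,\ad(-\infty)).
\end{equation}
The degree of a curve $C\to Y$ will mean its $L$-degree, which equals $c_2(\ad)$ on $C\times\PP^1$.

The $\CC^*$-fixed components of $Y$ are the flag varieties $Gy_\la=G/P_\la$, with $\la$ dominant and $\theta(\la)\leq B$. Here $P_\la$ has the roots with $\al(\la)\geq0$. The $T\times\CC^*$-fixed points are the $y_\la$. The points with a limit as $\tau\to\infty$ form a projective variety $Y^c$. It is a finite union of Schubert varieties in the usual affine Grassmannian, which parametrises the bundles whose trivialisation extends to $\PP^1-0$.

Let $a\in\ft$ be the equivariant parameter of $T$, and put $b=a+\la z$. At $y_\la$ the weights of $R\Gamma(\PP^1,\ad(-\infty))$ are
\begin{equation}\label{eq:weights}
\al(a)+jz,\qquad1\leq j\leq\al(\la).
\end{equation}
When $\al(\la)<0$ this means that the weights with $\al(\la)<j\leq0$ are subtracted. Adding them up,
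\begin{equation}\label{eq:c1}
c_1(L)|_{y_\la}=-\frac{h^\vee}z\big((b,b)-(a,a)\big).
\end{equation}

\begin{lem}\label{lem:val}
Let $R$ be a discrete valuation ring over $\CC$. If $y\in Y(R)$ and $0\neq\tau\in R$, then $\tau\cdot y$ extends to a point of $Y(R)$.
\end{lem}

\begin{proof}
We may assume that $\tau$ is not a unit. Lift $y$ to $\cG_B(R)$. Inside $\cG$, the set $\cG_B$ is defined by two conditions: $\cW$ maps onto $\fg((u))/u^{1-B}\fg[[u]]$, and $\cW\cap u^{B+1}\fg[[u]]=0$. So $\cW$ has a basis consisting of two kinds of vectors. Those of the first kind are $\xi u^j+(\text{terms of order}>-B)$, with $j\leq-B$ and $\xi$ in a basis of $\fg$. Those of the second kind are finitely many, have order $>-B$, and are independent modulo $u^{B+1}$ and the maximal ideal.

Substitute $\tau u$ for $u$ and saturate. The first vectors keep their form after division by $\tau^j$. A primitive combination of the others acquires, in some order $\leq B$, a coefficient of valuation at most that of $\tau^B$, while its terms of order $>B$ become divisible by $\tau^{B+1}$. Hence both conditions hold in the limit.
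\end{proof}

\begin{lem}\label{lem:bound}
If a connected complete $\CC^*$-invariant curve of degree at most $N$ meets $Gy_\la$ and $Gy_\mu$, then $\big||\la|-|\mu|\big|\leq N$.
\end{lem}

\begin{proof}
It is enough to treat the closure of one orbit, going from $Gy_\la$ at $\tau=0$ to $Gy_\mu$ at $\tau=\infty$. By \eqref{eq:c1} its degree is $h^\vee(|\mu|^2-|\la|^2)/w$, where $-w$ is the tangent weight of its normalisation at $\tau=\infty$. By \eqref{eq:TY} and \eqref{eq:weights}, $w\leq\theta(\mu)\leq\sqrt2\,|\mu|$ for dominant $\mu$. So the degree is at least $|\mu|-|\la|>0$.
\end{proof}

Let $\cU^k$ be the Uhlenbeck space of framed $G$-instantons of charge $k$ on $\CC^2$~\cite{BFG}. It is an affine cone of dimension $2h^\vee k$. Nekrasov's partition function is
$$
Z(a,\ep,z)=\sum_{k\geq0}q^k\int_{\cU^k}1,
$$
where $\ep$ and $z$ are the weights of $\CC^2$. It is symmetric in $\ep,z$ and $W$-invariant in $a$. From now on $q=t^{2h^\vee}$.

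\begin{lem}\label{lem:Z}
Consider the stable maps to $Y\times\PP^1$ of degree $(N,1)$ which have a single point over $\infty$ and send it to $y_\la$, with $B$ large. Rotate the second factor with weight $\ep$ at $0$. The integral of $1$ over this space is the coefficient of $t^N$ in $Z(a+\la z,\ep,z)$.
\end{lem}

\begin{proof}
We follow the argument of~\cite[section 6]{Br}. Based rational curves lift uniquely from $Y$ to $\cG$. By lemmas~\ref{lem:val} and~\ref{lem:bound}, those of degree $N$ in $\cG$ all lie in some $\cG_B$. So we may replace $Y$ by $\cG$. Translation by $u^\la$ takes $y_0$ to $y_\la$ and replaces $a$ by $a+\la z$, so we may take $\la=0$.

Since $\cG$ is homogeneous, the space is smooth and the maps without bubbles are dense. These maps are the framed instantons of charge $k$, where $N=2h^\vee k$, and $\cU^k$ is their closure in the space of based quasimaps to $\cG$~\cite{BFG}. As $\cG$ is closed in its projective embedding, Givental's contraction is a proper birational map onto $\cU^k$. So the two integrals agree.
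\end{proof}

\begin{thm}[\cite{Br}, \cite{BE}]\label{thm:BE}
The coefficients of $\ep z\log Z$ are regular along $\ep=0$, and also at $\ep=z=0$ for generic $a$. The series $F(b)=\lim_{\ep\to0}\ep\log Z(b,\ep,1)$ satisfies
$$
E_1(b)=(b,b)-2q\,\partial_qF(b).
$$
\end{thm}

This combines~\cite[corollary 3.7]{Br} with~\cite[corollary 1.5, theorem 1.6, proposition 2.5]{BE}, and their versions in several variables. The constants in \eqref{eq:toda} are fixed by the coefficient of $q_i$ in the Borel partition function used there. This coefficient is $1/z(z+\al_i(a))$, with $\al_0(a)=\ep-\theta(a)$.

We shall also need the next term of the expansion in $\ep$. Put
$$
A(b)=\lim_{\ep\to0}Z(b,\ep,1)\,Z(b,-\ep,1).
$$
The degree of a rational function will be that of its numerator minus that of its denominator.

\begin{lem}\label{lem:A}
The coefficients of $A$ are $W$-invariant rational functions, with poles only on the hyperplanes $\al(b)=l$, where $\al$ is a root and $l\geq1$ is an integer. The coefficient of $q^k$ has negative degree for $k>0$.
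\end{lem}

\begin{proof}
The integral over $\cU^k$ can have a pole along a hyperplane only if the corresponding subtorus fixes a point other than the vertex. A point of $\cU^k$ consists of a framed instanton and a cycle in $\CC^2$. A nontrivial instanton is a non-constant based map to $\cG$. Its Taylor coefficients at the base point have weights $i\ep+jz$ and $\al(a)+i\ep+jz$, with $i,j\geq1$. So the denominators are products of these forms, $\ep$ and $z$. This gives the first claim.

Restore $z$ by homogeneity. By theorem~\ref{thm:BE}, $\log A$ has at most a simple pole along $z=0$. Its coefficient of $q^k$ is homogeneous of degree $-2h^\vee k$. So at $z=1$ it has degree at most $1-2h^\vee k<0$.
\end{proof}

\section{Stable sections}\label{sec:sections}

Let $\cK_N$ be the stack of the following data:
\begin{itemize}
\item a nodal curve $p:\tS\to\Sigma$, obtained by attaching trees of rational curves to $\Sigma$;
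\item a $G$-bundle $\cF$ on $\tS\times\PP^1$ with $c_2(\ad\cF)=N$;
\item an isomorphism of $\cF|_{\tS\times\infty}$ with $p^*\cE$.
\end{itemize}
We require $c_2(\ad\cF)>0$ on $C\times\PP^1$ for each rational component $C$ with fewer than three nodes. The space $H_N$ is open in $\cK_N$.

Since $Rp_*\cO=\cO$, the restriction of $\cF$ to $\tS\times\Spec\CC[u]/u^n$ comes from $\Sigma$. So it defines a jet of $M^\circ$ at $\cE$. These jets form an affine space $\cA$, with weights $z,\dots,(n-1)z$, each of multiplicity $\dim M$. The universal jet is a $G(\CC[u]/u^n)$-torsor over $\Sigma\times\cA$. Twisting $Y$ by it gives a smooth quasi-projective fibration $\cY\to\Sigma\times\cA$.

Consider the open part of $\cK_N$ where the restrictions of $\cF$ to all lines $\{\sigma\}\times\PP^1$ have splitting type bounded by $B$. It is the stack of stable maps to the fibres of $\cY\to\cA$, of degree one over $\Sigma$ and of $L$-degree $N$. We call these maps \emph{stable sections}. So this open part is a Deligne--Mumford stack with a virtual class, and its coarse space is quasi-projective with a linearised action of $\CC^*$. By \eqref{eq:TY} its virtual dimension is $N$. By lemma~\ref{lem:free} the virtual class restricts to the fundamental class of $H_N$.

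\begin{lem}\label{lem:fixed}
Every point of $\cK_N$ has a limit as $\tau\to0$. One value of $B$ covers all of $\cK_N$, and the fixed locus is proper. If a fixed stable section has its main component in $\cE\times^GGy_\la$, where $\la=\sum n_i\omega_i$ in terms of the fundamental coweights, then
\begin{equation}\label{eq:ineq}
N\geq2r(g-1)\sum n_i .
\end{equation}
\end{lem}

\begin{proof}
Take a stable section. \'Etale locally on $\Sigma$, a trivialisation of its jet gives trivialisations of all the rescaled jets, including $\tau=0$. So lemma~\ref{lem:val} shows that the closure in $\cY\times\AA^1$ of the union of the rescaled curves is proper over $\AA^1$. Hence the limit exists.

A fixed stable section has the zero jet, so it maps to $\cE\times^GY$. Its main component is a reduction of $\cE$ to some $P_\la$. Let $\nu'$ be the degree of this reduction. The main component has degree $-\sum_\al\al(\la)\al(\nu')$. Let $\fn_i$ be the nilradical of $P_{\omega_i}$. The character $\sum_\al\al(\omega_i)\al$ of $P_{\omega_i}$ is a multiple $\kappa_i$ of $\det\fn_i$, and evaluating at $\omega_i$ gives $\kappa_i\geq2$. So the degree is $-\sum n_i\kappa_i\deg\fn_i$. Now \eqref{eq:ineq} follows from lemma~\ref{lem:codim} and $\dim\fn_i\geq r$.

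Thus $\la$ is bounded, and by lemma~\ref{lem:bound} one value of $B$ covers the fixed locus. The part of $\cK_N$ covered by $B$ is open and invariant, and it contains the limit of every point. So it is everything. The fixed locus is closed in the space of stable maps to the projective variety $\cE\times^GY^c$.
\end{proof}

\begin{lem}\label{lem:phi}
The inclusion $H_N\subset V_N$ extends to an equivariant map $\phi:\cK_N\to V_N$, and $\dim\phi(\cK_N-H_N)<N$. Every point of $\phi^{-1}(0)$ has a limit as $\tau\to\infty$.
\end{lem}

\begin{proof}
Consider the smooth stack of curves $\tS\to\Sigma$ with a $G$-bundle which has our type on $\Sigma$ and is topologically trivial on the rational components. It carries the line bundle $\cL=\det R\Gamma(\tS,\ad)^{-1}$. Where the bundle is trivial on the rational components it comes from $\Sigma$, so $\bs$ is defined there. The complement has codimension at least two, so $\bs$ extends. Pulling back along $x\mapsto\cF|_{\tS\times x}$ defines $\phi$.

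For a rational component $C$, let $\sigma_C$ be its node nearest to $\Sigma$. Let $\vartheta_C$ be the canonical section of $\det R\Gamma(C,\ad(-\sigma_C))^{-1}$. It vanishes exactly when the bundle on $C$ is nontrivial. We have
\begin{equation}\label{eq:factor}
\phi(\cF)=\bs(\cF|_{\Sigma\times\PP^1})\prod_C\vartheta_C^m,
\end{equation}
since this holds wherever the bundles on all the $C$ are trivial. At a zero of $\vartheta_C$ the bundle on $C$ has a nonzero dominant splitting type $\mu\in\Lambda_0$. So the order of the zero is at least $h^0(C,\ad(-\sigma_C))=2\rho(\mu)\geq2$.

Suppose that $\tS\neq\Sigma$, and let $N'<N$ be the degree of $\cF|_{\Sigma\times\PP^1}$. Then $\prod\vartheta_C$ has at most $(N-N')/2$ distinct zeros. By lemma~\ref{lem:free}, the vectors \eqref{eq:factor} fill a set of dimension at most $N'+(N-N')/2<N$. The same lemma takes care of the points outside $H_N$ with $\tS=\Sigma$.

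Finally, $\phi(\cF)=0$ means that \eqref{eq:factor} is the constant polynomial $\bs(\cE)$. Then for every $x\neq0$ the bundle is trivial on each $C\times x$. On $\Sigma\times x$ it is semistable with the same image in $M$ as $\cE$, hence isomorphic to $\cE$. So $\cF$ is the pull-back of $\cE$ over $\tS\times(\PP^1-0)$. The stable section therefore lies in the twist by $\cE$ of a Schubert variety. This is projective, so the limit exists.
\end{proof}

\begin{prop}\label{prop:vir}
The map $\phi$ is proper, and $\int_{[\cK_N]^{\rm vir}}1=p_Nz^{-N}$.
\end{prop}

\begin{proof}
Let $K$ be the coarse space of $\cK_N$, and $\overline K$ a linearised projective completion. Let $y$ be a point of $K$ over a discretely valued field, with $\phi(y)$ integral. For a rational number $v$, let $y_v\in\overline K$ be the specialisation of $\tau\cdot y$, where $\tau$ has valuation $v$. We must show that $y_0\in K$.

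In homogeneous coordinates one sees the following. Outside finitely many values of $v$, the point $y_v$ is fixed and locally constant. At an exceptional value, the limits of $y_v$ as $\tau\to0$ and $\tau\to\infty$ are the neighbouring fixed points $y_{v+}$ and $y_{v-}$. For $v\gg0$, $y_v$ is the specialisation of $\lim_{\tau\to0}\tau\cdot y$, so it lies in $K$ by lemma~\ref{lem:fixed}.

Now let $v$ decrease to $0$. If $y_{v+}\in K$ then $y_v\in K$, because $K$ is open and invariant. If also $v>0$, then $\phi(y_v)=0$, because the weights of $V_N$ are positive. So $y_{v-}\in K$ by lemma~\ref{lem:phi}. Hence $y_0\in K$, and $\phi$ is proper. The formula follows from lemmas~\ref{lem:push} and~\ref{lem:phi}.
\end{proof}

\section{Computation of $p_N$}\label{sec:comp}

Let $\cE'$ be any bundle in $\Bun$ and let $\la$ be dominant. Consider the $\CC^*$-fixed stable sections of $\cE'\times^GY$ of degree $N$ whose main component lies in $\cE'\times^GGy_\la$. Let $\cK_{\la,N}(\cE')$ be their moduli space, and put
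\begin{equation}\label{eq:c}
c_{\la,N}=\prod_{j=1}^{n-1}(jz)^{(1-g)\dim G}\int_{[\cK_{\la,N}(\cE')]^{\rm vir}}\frac1{e(\mathcal N^{\rm vir})},
\end{equation}
where $\mathcal N^{\rm vir}$ is the virtual normal bundle in the space of all stable sections of $\cE'\times^GY$.

In a family of bundles $\cE'$ of finite type, the degree of the main component is bounded below. So by lemma~\ref{lem:bound}, for large $B$ the spaces $\cK_{\la,N}(\cE')$ form a proper family. Since $\Bun$ is irreducible, $c_{\la,N}$ does not depend on $\cE'$.

For $\cE'=\cE$, the product in \eqref{eq:c} is the inverse Euler class of $\cA$. So virtual localisation~\cite{GP} and proposition~\ref{prop:vir} give
\begin{equation}\label{eq:sum}
p_Nz^{-N}=\sum_{\la\text{ dominant}}c_{\la,N},
\end{equation}
and $c_{\la,N}=0$ unless \eqref{eq:ineq} holds.

We now take $\cE'$ to be induced from a $T$-bundle of degree $\nu$, and localise with respect to $T$ as well. The product in \eqref{eq:c} is the value at $a=0$ of the equivariant Euler class of $\sum_ju^jR\Gamma(\Sigma,\ad\cE')$, and we replace it by this class. The main component of a fixed section is now the constant section at some $y_\la$, where $\la$ runs over a $W$-orbit. We set $z=1$ and $b=a+\la$.

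The constant section has degree $-2h^\vee(\la,\nu)$. By \eqref{eq:TY}, \eqref{eq:weights} and Riemann--Roch on $\Sigma$, its contribution, including the prefactor, is
$$
\prod_\al\pi_\al^{\,\al(\nu)+1-g},\qquad\pi_\al=\frac{\Gamma(1+\al(b))}{\Gamma(1+\al(a))}.
$$
Each $\pi_\al$ is a rational function of $a$, and $\pi_\al\pi_{-\al}=(-1)^{\al(\la)}\al(b)/\al(a)$. So the contribution is
\begin{equation}\label{eq:main}
q^{-(\la,\nu)}\prod_\al\pi_\al^{\,\al(\nu)}\cdot\left(\frac{(-1)^{2\rho(\la)}\delta(a)}{\delta(b)}\right)^{g-1}.
\end{equation}

\begin{lem}\label{lem:tails}
Summing over all the fixed rational trees attached to the constant section multiplies \eqref{eq:main} by $A(b)^{1-g}\,e^{\partial_\nu F(b)}$.
\end{lem}

\begin{proof}
Take the largest connected subcurve which contains $\Sigma$ and maps to the constant section. Mark the $l$ points where branches leave it. This is a point of the Fulton--MacPherson space $\Sigma[l]$. The localisation formula gives the factor
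$$
S=\sum_{l\geq0}\frac1{l!}\int_{\Sigma[l]}\prod_{i=1}^l\gamma(a+\nu\eta_i,\psi_i).
$$
Here $\psi_i$ is the cotangent class at the $i$-th point and $\eta_i$ is the pull-back of the class $\eta$ of a point of $\Sigma$. The series $\gamma(a,\psi)=O(q)$ is the sum of the weights of all branches at $y_\la$, including the smoothing of the node. It does not depend on $\Sigma$ or $\nu$. Note that $\gamma(a+\nu\eta_i,\psi_i)=\gamma(a,\psi_i)+\eta_i\partial_\nu\gamma(a,\psi_i)$.

We argue as in~\cite{EGL}. The expression $S$ makes sense for any smooth projective curve, connected or not, and any class $\eta\in H^2$. It is multiplicative for disjoint unions. In a monomial of top degree on $\Sigma[l]$, some point carries $1$, $\psi_i$ or $\eta_i$. The string, dilaton or divisor equation removes that point. By induction, each coefficient of $S$ is a universal polynomial in the Euler characteristic $\chi$ and in $\int\eta$. Multiplicativity then forces $S=\exp(\chi S_1+S_2\int\eta)$ for two fixed series $S_1$, $S_2$.

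To find them, take the curve to be $\PP^1$ and localise with respect to its rotation. The trees gather over $0$ and $\infty$. For a $T$-bundle of degree $\nu$, the parameters at these points are $a+\nu\ep$ and $a$. By lemma~\ref{lem:Z},
$$
S=\lim_{\ep\to0}Z(b+\nu\ep,\ep,1)\,Z(b,-\ep,1)=A(b)\,e^{\partial_\nu F(b)}.
$$
For $\eta=0$ the same computation gives $A(b)$. So $e^{2S_1}=A(b)$ and $S_2=\partial_\nu F(b)$.
\end{proof}

\begin{thm}\label{thm:nek}
For $\la\in\Lambda$ and $b=a+\la$, put
$$
S_\la(a)=q^{-(\la,\nu)}\,e^{\partial_\nu F(b)}\prod_\al\left(\frac{\Gamma(1+\al(b))}{\Gamma(1+\al(a))}\right)^{\al(\nu)}\left(\frac{(-1)^{2\rho(\la)}\delta(a)}{\delta(b)A(b)}\right)^{g-1}.
$$
The sum of the $S_\la(a)$ over a $W$-orbit is regular at $a=0$, coefficient by coefficient. Its value there has order at least $2r(g-1)\sum n_i$ in $t$, where $\sum n_i\omega_i$ is the dominant element of the orbit. The sum of these values over all orbits is $\cP(t)$.
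\end{thm}

\begin{proof}
By \eqref{eq:main} and lemma~\ref{lem:tails}, the coefficient of $t^N$ in the sum over an orbit is the $T$-equivariant version of \eqref{eq:c}. This is an integral over a proper space, of a class whose denominators have nonzero $\CC^*$-weight. So it is regular at $a=0$, with value $c_{\la,N}$. Now use \eqref{eq:ineq} and \eqref{eq:sum}.
\end{proof}

\section{The periodic Toda lattice}\label{sec:toda}

Our aim is to prove $\delta A=J$. We show that both sides satisfy the same residue conditions along their polar hyperplanes, and that these conditions have a unique solution.

\begin{thm}[\cite{GW}, \cite{Et}, \cite{Mr}]\label{thm:int}
There are homogeneous generators $I_1=(b,b),I_2,\dots,I_r$ of $\CC[\ft]^W$ and commuting differential operators $D_j=I_j(\partial)+D_j'$, with $D_1$ as in \eqref{eq:toda}. The order of $D'_j$ is less than $\deg I_j$, and its coefficients are polynomials without constant term in the $q_ie^{\al_i^\vee}$.
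\end{thm}

For $\beta=(\beta_0,\dots,\beta_r)$ write $\mathbf q^\beta=\prod q_i^{\beta_i}$ and $\bar\beta=\sum\beta_i\al_i^\vee$. The monomials with $\bar\beta=0$ are the powers of $q$. The Floquet solution is the unique eigenfunction of $D_1$ of the form
$$
e^b\Big(1+\sum_{\bar\beta\neq0}c_\beta(b)\,\mathbf q^\beta e^{\bar\beta}\Big),\qquad c_\beta\in\CC(\ft).
$$
It is found recursively, each step being a division by $(b+\bar\beta,b+\bar\beta)-(b,b)$. By uniqueness it is an eigenfunction of every $D_j$, with eigenvalue $E_j(b)=I_j(b)+O(q)$.

\begin{lem}\label{lem:E}
The coefficients of $E_j$ have poles only on the hyperplanes $\al(b)=l$, with $l\geq1$ an integer. The coefficient of $q^k$ has degree less than $\deg I_j$ for $k>0$.
\end{lem}

\begin{proof}
The recursion shows that the poles lie on hyperplanes and that $\deg c_\beta\leq0$. The bound on the degree follows by reading off the coefficient of $e^b$ after applying $D_j$.

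Suppose that $b+\mu=wb$ along a hyperplane, with $0\neq\mu\in\Lambda_0$ and $w\in W$. Then $w$ is a reflection $s_\al$ and $\al(b)$ is a nonzero integer. At a general point of any other hyperplane, a generic linear combination of the $I_j$ therefore separates $b$ from the points $b+\mu$. Running the recursion with the same combination of the $D_j$ produces no pole there.
\end{proof}

Fix a root $\al$ and an integer $l\geq1$. Write
$$
b=b_0+\tfrac12(l+s)\al^\vee,\qquad\al(b_0)=0,\qquad b'=b-l\al^\vee .
$$
Let $\Bbbk$ be the field of rational functions of $b_0$. We expand functions of $b$ in $\Bbbk((s))[[q]]$. The reflection $s_\al$ takes $b'$ to the point $b$ with $s$ replaced by $-s$. Put
$$
v=E_1(b)-(b,b)|_{s=0}.
$$
Modulo $q$ this is $s$ times a unit. So $\Bbbk((s))[[q]]=\Bbbk((v))[[q]]$, and residues may be computed in either variable. An element $f$ lies in $\Bbbk[[v,q]]$ if and only if $\Res fv^i\,dv=0$ for all $i\geq0$.

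Let the $D_j$ act on the completed free module over $\Bbbk[[s,\mathbf q]]$ spanned by the $e^{b+\mu}$, $\mu\in\Lambda_0$. Modulo $(s,\mathbf q)$ the operator $D_1$ is diagonal, and the eigenvalue $(b,b)$ occurs only for $e^b$ and $e^{b'}$. The corresponding spectral projector cuts out a free summand of rank two, which we call the \emph{block}. It is preserved by all the $D_j$, and the projections of $e^b$ and $e^{b'}$ form a basis. Over $\Bbbk((s))[[\mathbf q]]$ it is spanned by the Floquet solutions with exponents $b$ and $b'$.

\begin{lem}\label{lem:W}
The series $E_j$ are $W$-invariant.
\end{lem}

\begin{proof}
For $E_1$ this follows from theorem~\ref{thm:BE}. Take $\al=\al_i$ simple, fix $k$, and let $l>ka_i$. The matrix entry of $D_j$ on the block leading from $b$ to $b'$ involves only monomials with $\bar\beta=-l\al_i^\vee$. These have $\beta_0>k$. So modulo $q_0^{k+1}$ the matrices are triangular, with diagonal entries $E_j(b)$ and $E_j(b')$.

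Let $\gamma_j$ be the other off-diagonal entry. The only shortest path from $b'$ to $b$ consists of $l$ steps $\al_i^\vee$, so $\gamma_1$ is $q_i^l$ times a unit. Commutativity gives
$$
\gamma_1\big(E_j(b)-E_j(b')\big)\equiv\gamma_j\big(E_1(b)-E_1(b')\big)\pmod{q_0^{k+1}}.
$$
At $s=0$ we have $b'=s_\al b$, so the right hand side vanishes. Thus $E_j(b)\equiv E_j(s_\al b)$ modulo $q^{k+1}$ on infinitely many parallel hyperplanes, and hence identically.
\end{proof}

\begin{lem}\label{lem:resJ}
$\Res J\,v^i\,ds=0$ for all $i\geq0$.
\end{lem}

\begin{proof}
Let $f$ be a polynomial in the $E_j$ with coefficients in $\Bbbk$. By lemma~\ref{lem:W}, the trace of the corresponding operator on the block is $f(s)+f(-s)$. So this sum has no pole, and $\Res f\,s\,ds=0$.

Apply this to $f=E_j^kv^i$, and put $w=s\,ds/dv\neq0$. We get $E_j^kw\in\Bbbk[[v,q]]$ for all $k\geq0$. Since $\Bbbk[[v,q]]$ is a noetherian normal domain, $E_j\in\Bbbk[[v,q]]$. Computing the Jacobian in the coordinates $(v,b_0)$ gives $J\,ds=h\,dv$ with $h\in\Bbbk[[v,q]]$, and the claim follows.
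\end{proof}

\begin{lem}\label{lem:resA}
$\Res\delta A\,v^i\,ds=0$ for all $i\geq0$.
\end{lem}

\begin{proof}
Choose $\la\in\Lambda$ with $\al(\la)=l$. We repeat the computation of section~\ref{sec:comp} for the curve $\PP^1$ and the trivial bundle, keeping the rotation parameter $\ep$. We insert $e^{y\Omega}$, where $y$ is a formal variable. The class $\Omega$ is the push-forward from the universal curve of $c_1(L)$ times the equivariant class of $0\in\PP^1$.

On a fixed locus with main component at $y_\la$ and trees of degree $2h^\vee k$ over $0$, we have $\Omega=c_1(L)|_{y_\la}+2h^\vee k\ep$. So the insertion replaces $q$ by $qe^{2h^\vee y\ep}$ in the factor $Z(b,\ep,1)$. By \eqref{eq:c1}, \eqref{eq:main} and theorem~\ref{thm:BE}, the total contribution of $y_\la$ at $\ep=0$ is
\begin{equation}\label{eq:g0}
(-1)^{2\rho(\la)}\,\frac{\delta(b)A(b)}{\delta(a)}\,\exp\big(-h^\vee y\,(E_1(b)-(a,a))\big),\qquad b=a+\la .
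\end{equation}

Now localise only with respect to $\CC^*$ and the identity component of $\ker\al\subset T$. One fixed component in $Y$ is the line joining $y_\la$ and $y_{s_\al\la}$. The fixed stable sections whose main component lies in this line form a proper space in each degree, by lemma~\ref{lem:bound}. Their normal weights do not vanish identically on $\al(a)=\ep=0$. So the sum of \eqref{eq:g0} for $\la$ and for $s_\al\la$ is regular along $\al(a)=0$.

Here $\al(a)=s$ and $a+s_\al\la=b'$. The two signs agree, and $\delta A$ is anti-invariant under $W$. Expanding in $y$, we find that $f(s)-f(-s)$ has no pole for $f=\delta A\,v^i$. Hence $\Res f\,ds=0$.
\end{proof}

\begin{prop}\label{prop:jac}
$\delta A=J$.
\end{prop}

\begin{proof}
Both sides equal $\delta$ modulo $q$. Suppose they differ, and let $R(b)$ be the first nonzero coefficient of the difference. By lemmas~\ref{lem:resJ} and~\ref{lem:resA}, $\Res R\,v_0^i\,ds=0$ for all $i\geq0$, where $v_0$ is $v$ modulo $q$. As $v_0$ is a local coordinate, $R$ has no pole along $\al(b)=l$. This holds for all $\al$ and $l$.

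By lemmas~\ref{lem:A} and~\ref{lem:E}, $R$ is then a polynomial of degree less than $\sum(\deg I_j-1)=\deg\delta$. It is anti-invariant by lemma~\ref{lem:W}, hence divisible by $\delta$. So $R=0$, a contradiction.
\end{proof}

Theorems~\ref{thm:BE} and~\ref{thm:nek} and proposition~\ref{prop:jac} now yield our main result.

\begin{thm}\label{thm:main}
Let $G$ be simple of adjoint type, $g\geq2$ and $\nu\in\Lambda$, excluding the trivial type for $G=PGL_2$, $g=2$. Let $E_1,\dots,E_r$ be the Floquet eigenvalues of the Toda lattice \eqref{eq:toda} and $J=\delta+O(q)$ their Jacobian. Define $F=O(q)$ by $E_1=(b,b)-2q\,\partial_qF$. Then the quantum period of $M$ is
$$
\cP(t)=\sum_{\la\in\Lambda}q^{-(\la,\nu)}\,e^{\partial_\nu F(b)}\prod_\al\left(\frac{\Gamma(1+\al(b))}{\Gamma(1+\al(a))}\right)^{\al(\nu)}\left(\frac{(-1)^{2\rho(\la)}\,\delta(a)}{J(b)}\right)^{g-1}\Bigg|_{a=0},
$$
where $q=t^{2h^\vee}$, $b=a+\la$, and the product is over all roots. The sum over each $W$-orbit is regular at $a=0$, and only finitely many orbits contribute to each power of $t$.

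For $G=PGL_{r+1}$ and coprime degree, this series is the Gromov--Witten quantum period \eqref{eq:GW} of the moduli space of stable vector bundles with fixed determinant. \qed
\end{thm}

\begin{rem}\label{rem:mono}
We may replace $(-1)^{2\rho(\la)}\delta(a)$ by $\prod_{\al>0}\pi^{-1}\sin\pi\al(b)$, since their ratio is independent of $\la$ and equals $1$ at $a=0$. Up to a constant, this product is the Jacobian of the fundamental characters at $\exp(2\pi ib)$. So the factor attached to each handle of $\Sigma$ is the Jacobian of the map from Toda eigenvalues to Floquet multipliers.
\end{rem}

\section{Large genus and the case $G=PGL_2$}\label{sec:ex}

In low degree only the ground state $\la=0$ contributes.

\begin{cor}
For every $\nu$,
$$
\cP(t)\equiv\big((J/\delta)(0)\big)^{1-g}\pmod{t^{2r(g-1)}}.
$$
If $r(g-1)>h^\vee$, then $\cP=1+4(g-1)(h^\vee-1)\,d_G\,t^{2h^\vee}+\cdots$, where $d_G$ is the degree of the closed orbit of $G$ in $\PP(\fg)$.
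\end{cor}

\begin{proof}
By theorem~\ref{thm:nek} the nonzero orbits do not contribute in this range, and $\partial_\nu F(0)=0$ by $W$-invariance. The space $\cU^1$ is the product of $\CC^2$ and the closure of the minimal nilpotent orbit. So the coefficient of $q$ in $Z(0,\ep,1)$ is $d_G\,\ep^{-1}(1+\ep)^{2-2h^\vee}$, and $A(0)=1-4(h^\vee-1)d_G\,q+\cdots$.
\end{proof}

For $G=PGL_2$, put $\eta=\al(b)$ and $l=\al(\la)$. Then $D_1$ is the Mathieu operator, $q=t^4$, and
$$
E_1=\frac{\eta^2}2+\frac{4q}{\eta^2-1}+\frac{4(5\eta^2+7)\,q^2}{(\eta^2-1)^3(\eta^2-4)}+\cdots,\qquad J=\frac{dE_1}{d\eta}.
$$

\begin{ex}
Take even degree and $g\geq3$. The Hill discriminant $\Delta(E)$ of the Mathieu operator satisfies $\Delta(E_1)=\cos\pi\eta$. By remark~\ref{rem:mono},
$$
\cP=\sum_{\Delta(E)=\pm1}\left(-\frac{\Delta'(E)}{\pi^2}\right)^{g-1}.
$$
The sum runs over the periodic and antiperiodic eigenvalues, and each pair issuing from $E=l^2/2$ is expanded in $q$.

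For $g=3$, the orbits $l=0,\pm1,\pm2$ give
$$
\cP=1+(16+8)\,q+\big(81+76+\tfrac12\big)\,q^2+\cdots=1+24\,q+\tfrac{315}2\,q^2+\cdots.
$$
These are the first terms of $\sum_k(4k)!\,q^k/k!^8$, the quantum period of a smooth quartic in $\PP^7$. This is as expected, since for non-hyperelliptic $\Sigma$ the moduli space of rank two bundles with trivial determinant is the Coble quartic.
\end{ex}

\begin{ex}
Take odd degree, with $\al(\nu)=1$. This is the case studied in~\cite{Mu}. For $g=2$, the orbit $l=\pm1$ contributes $4$ to the coefficient of $t^2$. The orbits $l=0$ and $l=\pm2$ contribute $8$ and $1$ to that of $t^4$. So
$$
\cP=1+4t^2+9t^4+\cdots,
$$
in agreement with the quantum period $\sum_k(2k)!^2\,t^{2k}/k!^6$ of the intersection of two quadrics in $\PP^5$~\cite{CCGK}.
\end{ex}

\end{document}
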